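\documentclass[reqno,10pt]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\T}{{\mathbb T}^d}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ha}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\begin{document}
\title[Partial regularity for monotone mean-field games]{Partial Regularity for
Stationary First-Order Monotone Mean-Field Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

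\begin{abstract}
Monotonicity methods produce solutions of discounted stationary first-order
mean-field games in Lebesgue and Sobolev spaces. We prove that, for smooth and
strictly monotone Hamiltonians satisfying natural growth bounds, these solutions
are $C^\infty$ outside a closed null set, the vacuum, and we bound its Hausdorff
dimension. The result holds in every dimension $d$, for large data, and for
non-separable Hamiltonians.

For quadratic Hamiltonians with singular congestion, the vacuum has dimension at
most $d-1$, which is optimal. For regular Hamiltonians with coupling $m^\theta$,
its dimension is at most $d-2/(2+\theta)$. In that case, we also obtain the optimal
estimate $|\{m\le\eps\}|\le C\eps$ and show that the value function is a viscosity
solution on the whole torus, differentiable outside a countably
$(d-1)$-rectifiable set.
\end{abstract}
\maketitle

\section{Introduction}

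Mean-field games (MFGs) \cite{LL,HMC} describe equilibria among many small agents
through a Hamilton--Jacobi equation for the value function $u$ and a transport
equation for the density $m$. Without noise, and with local interactions, neither
equation has a smoothing effect on its own. Existence is nevertheless well understood, by
convex duality for separable Hamiltonians \cite{CG} and by monotone operators for
general ones \cite{FG,FGU,GU}. In particular, Ferreira, Gomes, and \"U\c{c}er
\cite{FGU} solved the following problem for Hamiltonians with power growth or
singular congestion.

\begin{problem}\label{prob}
Given $H\colon\T\times\R^d\times\R^+\to\R$ and $V\colon\T\to\R$, find $m\ge0$ and
$u$ such that
\begin{equation}\label{mfg}
\begin{cases}
u+H(x,Du,m)=V(x),\\
m-\div\big(mD_pH(x,Du,m)\big)=1.
\end{cases}
\end{equation}
\end{problem}

\begin{definition}[Strong solution \cite{FGU}]
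A pair $(m,u)\in L^1(\T)\times W^{1,1}(\T)$ with $m\ge0$ is a strong solution if
\begin{enumerate}
\item $u+H(x,Du,m)\le V$ a.e., with equality a.e.\ in $\{m>0\}$;
\item the flux $mD_pH(x,Du,m)$ is integrable, and the second equation in
\eqref{mfg} holds in the sense of distributions.
\end{enumerate}
On $\{m=0\}$, the Hamiltonian and the flux are understood as limits as $m\to0^+$.
\end{definition}

This paper asks how far such solutions are from being classical when the data are
smooth. Eliminating $m$ turns \eqref{mfg} into a quasilinear equation for $u$,
whose ellipticity is lost on the \emph{vacuum} $\Sigma=\{m=0\}$. The known
classical solutions arise when the vacuum is excluded from the start, either by a
coupling that tends to $-\infty$ at $m=0$ \cite{Ev,Mu1} or by a small oscillation
of $V$ \cite{GMT}. When the vacuum is allowed, $u$ is known to be H\"older
continuous \cite{ADGU}, and Sobolev estimates are available for separable
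Hamiltonians \cite{FG,GM}. Finer results concern time-dependent games in one
dimension \cite{CMP,Mu2}. To our knowledge, no bound on the dimension of the
singular set of \eqref{mfg} was known for $d\ge2$, even for $H=|p|^2-m$.

Our main result is such a bound. Its hypotheses, stated in
Section~\ref{ss:ass}, are strict monotonicity, power growth at infinity with
exponents $\alpha,\beta$, and bounds near $m=0$ of the form
$D^2_{pp}H\approx m^{-\tau}$ and $-\partial_mH\gtrsim m^{\theta-1}$. We set
$\gamma=\alpha(\beta+1)/\beta$.

\begin{theorem}\label{thm:main}
Suppose that Assumptions~\ref{a:mono}, \ref{a:growth}, and \ref{a:vac} hold. Then
Problem~\ref{prob} has a strong solution with $u$ Lipschitz and $m$ continuous. It
is the only strong solution in $L^{\beta+1}\times W^{1,\gamma}$ with flux in
$L^{\gamma'}$. The closed set $\Sigma=\{m=0\}$ has Lebesgue measure zero, $(m,u)$
is a $C^\infty$ solution of \eqref{mfg} in $\T\setminus\Sigma$, and
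\begin{equation}\label{dim}
\dim_{\Ha}\Sigma\le d-\frac{2(1-\tau)}{2+\theta-\tau}.
\end{equation}
Moreover, for a.e.\ starting point, the flow of the feedback $-D_pH(x,Du,m)$ exists
for all $t\ge0$ and never meets $\Sigma$.
\end{theorem}

For singular congestion, we improve \eqref{dim} to the optimal bound.

\begin{theorem}\label{thm:cong}
Let $H=a(x)|p|^2/m^\tau-b(x)m^\beta$, where $0<\tau\le1$, $\beta>\tau$, the
functions $a,b,V$ are smooth, and $a,b>0$. Then the solution in
Theorem~\ref{thm:main} satisfies $u\in C^1(\T)$ and $\dim_{\Ha}\Sigma\le d-1$.
\end{theorem}

If $H$ is regular at $m=0$, the equation is more degenerate and $u$ may have
corners. The last theorem describes the solution across the vacuum in this case.

\begin{theorem}\label{thm:reg}
Suppose that Assumptions~\ref{a:mono}, \ref{a:growth}, and \ref{a:reg} hold. Then
the solution in Theorem~\ref{thm:main} has the following properties.
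\begin{enumerate}
\item[(i)] $|\{m\le\eps\}|\le C\eps$ for all $\eps>0$, and
$\Ha^{d-2/(2+\theta)}(\Sigma)<\infty$.
\item[(ii)] $u$ is a viscosity solution of $u+H(x,Du,m(x))=V$ on all of $\T$.
\item[(iii)] $m$ is H\"older continuous, $u$ is semiconcave with a H\"older modulus,
and the set where $u$ is not differentiable is countably $(d-1)$-rectifiable.
\end{enumerate}
\end{theorem}

Singularities of dimension $d-1$ do occur.

\begin{proposition}\label{prop:ex}
Let $H=|p|^2/m^\tau-m^\beta$ with $0\le\tau\le1$ and $\beta>\tau$, and let
$V=\Lambda\cos(2\pi x_1)$. If $\Lambda$ is large, then $\{x_1=0\}\subset\Sigma$. If
also $\tau=0$, then $u$ is not differentiable at any point of $\{x_1=0\}$, and
$|\{m\le\eps\}|\ge c\eps$ for small $\eps$.
\end{proposition}

Thus the dimensions in Theorems~\ref{thm:cong} and \ref{thm:reg}(iii) and the
volume bound in Theorem~\ref{thm:reg}(i) are sharp. We do not know whether
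$\dim_{\Ha}\Sigma\le d-1$ in the setting of Theorem~\ref{thm:reg}.

The following Hamiltonians, with smooth coefficients and $a,b>0$, satisfy our
assumptions. For each of them, our solution is the one constructed in \cite{FGU}.
\begin{itemize}
\item \textbf{Power growth:} $a(x)(1+|p|^2)^{\alpha/2}+c(x)\cdot p-b(x)m^\beta$
with $\alpha>1$ and $\beta>0$. Theorem~\ref{thm:reg} applies with $\theta=\beta$.
\item \textbf{Non-singular congestion:} $a(x)|p|^2/(1+m)^r-b(x)m$ with $0<r<1$.
Theorem~\ref{thm:reg} applies with $\alpha=2/(1+r)$ and $\beta=\theta=1$.
\item \textbf{Singular congestion:} the Hamiltonian of Theorem~\ref{thm:cong}, for
which $\alpha=2\beta/(\beta+\tau)$ and $\theta=\beta$.
\end{itemize}

The vacuum is small because agents enter the game everywhere: where $m$ is small,
the flux is small but its divergence is close to $-1$, and monotonicity bounds its
derivatives. Source terms have been used in this way to study critical sets for the
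$p$-Laplacian \cite{DS,Lou} and the Laplacian \cite{BCM}. To prove that $m$ is
continuous, we use affine functions of $Du$, as in the theory of very degenerate
equations \cite{SV,CF} (see also \cite{Gr,St}), together with DiBenedetto's
alternative \cite{DiB}. The H\"older estimate runs this alternative simultaneously
in a family of thin ellipsoids, one for each velocity, and uses a version of
Savin's small perturbation theorem \cite{Sa}.

Section~\ref{s:pre} contains the assumptions and auxiliary lemmas.
Sections~\ref{s:main}, \ref{s:cong}, and \ref{s:reg} prove the three theorems, and
Section~\ref{s:ex} proves Proposition~\ref{prop:ex}.

\section{Preliminaries}\label{s:pre}

\subsection{Notation}
Subscripts denote derivatives; for example, $H_p=D_pH$ and $u_k=\partial_{x_k}u$.
Positive constants $c,C$ may change from line to line, and $X\approx Y$ means
$cY\le X\le CY$. Given a pair $(m,u)$, we evaluate $H$ and its derivatives at
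$(x,Du,m)$ and write
\[
\xi=H_p(x,Du,m),\qquad \sigma=m\xi .
\]
We fix a smooth nonincreasing function $\psi$ with $\psi=1$ on $(-\infty,1]$ and
$\psi=0$ on $[2,\infty)$.

\subsection{Assumptions}\label{ss:ass}
The first assumption is a strict form of the monotonicity condition of
\cite{FGU}, which for smooth $H$ reads $Q\ge0$.

\begin{assumption}\label{a:mono}
$H$ and $V$ are $C^\infty$, $H_m<0$, and $H_{pp}>0$. There is $\lambda>0$ such that,
at every $(x,p,m)$ and for all $(\mu,q)\in\R\times\R^d$,
\[
Q[\mu,q]:=-H_m\mu^2+m\mu H_{pm}\cdot q+mH_{pp}q\cdot q
\ge\lambda\big(-H_m\mu^2+mH_{pp}q\cdot q\big).
\]
\end{assumption}

\begin{assumption}\label{a:growth}
There are $\alpha>1$, $\beta>0$, and $C>0$ such that
\begin{enumerate}
\item[(a)] $H\ge C^{-1}|p|^\alpha-C(m^\beta+1)$ everywhere;
\item[(b)] $H\le C-C^{-1}m^\beta$ whenever $m^\beta\ge C|p|^\alpha$;
\item[(c)] for each $\Lambda\ge1$ there is $C_\Lambda$ such that, if $|p|\ge1$ and
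$\Lambda^{-1}|p|^\alpha\le m^\beta\le\Lambda|p|^\alpha$, then
$-mH_m\ge C_\Lambda^{-1}|p|^\alpha$, $H_{pp}\ge C_\Lambda^{-1}|p|^{\alpha-2}I$, and
\[
|D_x^iD_p^j\partial_m^kH|\le C_\Lambda|p|^{\alpha-j}m^{-k}\qquad(i+j+k\le2).
\]
\end{enumerate}
\end{assumption}

\begin{assumption}\label{a:vac}
There are $\tau\in[0,1]$ and $\theta>0$ such that, for each $R$, the following
bounds hold on $\{|p|\le R,\ m\le R,\ H\le R\}$, with constants depending on $R$:
\begin{gather*}
H_{pp}\approx m^{-\tau}I,\qquad |H_m|\ge cm^{\theta-1},\qquad
|H_p|+|H_{xp}|\le Cm^{-\tau/2},\\
|H_{xx}|\le C,\qquad m^2|H_{xm}|^2\le C|H_m|.
\end{gather*}
\end{assumption}

\begin{assumption}\label{a:reg}
$H(x,p,m)=h(x,p,m^\theta)$, where $\theta>0$ and $h=h(x,p,s)$ is $C^\infty$, with
$h_s<0$ and $h_{pp}>0$, on $\T\times\R^d\times[0,\infty)$.
\end{assumption}

Assumption~\ref{a:reg} implies Assumption~\ref{a:vac} with $\tau=0$. All four
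assumptions are preserved when $H$ is replaced by $H-V$. \emph{From now on, $V$ is
absorbed into $H$.}

\subsection{The differentiated system}
For $0\le\delta\le1$, let $H^\delta=H-\delta\log m$, and consider
\begin{equation}\label{mfgd}
u+H^\delta(x,Du,m)=0,\qquad \div\sigma=m-1.
\end{equation}
This regularization is also used in \cite{Mu1}. The corresponding quadratic form is
$Q^\delta=Q+\delta\mu^2/m$. For a smooth solution with $m>0$, the first equation
gives
\begin{equation}\label{dHJ}
|H^\delta_m|\,m_k=\xi\cdot Du_k+u_k+H_{x_k}.
\end{equation}
Consequently,
\begin{equation}\label{lin}
\sigma_k=ADu_k+f^k,\qquad \div\big(ADu_k+f^k-me_k\big)=0,
\end{equation}
where $(e_k)$ is the standard basis and
\begin{equation}\label{Af}
A=mH_{pp}+\frac{(\xi+mH_{pm})\otimes\xi}{|H^\delta_m|},\qquad
f^k=mH_{px_k}+\frac{u_k+H_{x_k}}{|H^\delta_m|}\,(\xi+mH_{pm}).
\end{equation}
The matrix $A$ need not be symmetric, but
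\begin{equation}\label{ell}
Aq\cdot q=Q^\delta\big[\xi\cdot q/|H^\delta_m|,\,q\big]\ge\lambda mH_{pp}q\cdot q .
\end{equation}

\begin{lemma}\label{lem:smooth}
Suppose that a smooth solution of \eqref{mfgd} satisfies $|u|+|Du|+m+1/m\le R$ in
$B_r$. Then all derivatives of $(m,u)$ are bounded in $B_{r/2}$ in terms of $H,R,r$,
uniformly in $\delta$.
\end{lemma}
\begin{proof}
Equation \eqref{lin} is uniformly elliptic with bounded data, so the De
Giorgi--Nash theorem bounds $Du$ in a H\"older space. Since $m$ is a smooth function
of $(x,u,Du,\delta)$, Schauder estimates for \eqref{lin} can be iterated.
\end{proof}

\subsection{Tools from regularity theory}
We use De Giorgi's oscillation lemma in the following standard form; see
\cite[Chapter~7]{Gi}.

\begin{lemma}\label{lem:DG}
Let $v\ge0$ be bounded and locally Lipschitz in $B_{2\rho}$. Suppose that, for all
$k\ge0$ and $\zeta\in C_c^\infty(B_{2\rho};[0,1])$,
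\begin{equation}\label{cacc}
\int|D(v-k)_+|^2\zeta^2\le\Gamma\int(v-k)_+^2|D\zeta|^2
+\Theta^2|\{v>k\}\cap\supp\zeta|.
\end{equation}
If $k_0\ge0$ and $|\{v\le k_0\}\cap B_\rho|\ge\nu|B_\rho|$ with $\nu>0$, then
\[
\sup_{B_{\rho/2}}(v-k_0)_+\le(1-\eta)\sup_{B_{2\rho}}(v-k_0)_++C\Theta\rho,
\]
where $\eta\in(0,1)$ and $C$ depend only on $d,\Gamma,\nu$.
\end{lemma}

The next lemma, a variant of the boxing inequality, gives all our dimension bounds for $\Sigma$.

\begin{lemma}\label{lem:cover}
Let $Z\subset\T$ be compact and $0<\kappa\le1$. Suppose that, for a sequence
$\rho\to0$, there are Lipschitz functions $g\ge0$, equal to $1$ near $Z$, with
$\int g\le C\rho^\kappa$ and $\int|Dg|\le C\rho^{\kappa-1}$. Then
$\Ha^{d-\kappa}(Z)<\infty$.
\end{lemma}
\begin{proof}
By the coarea formula, some set $E=\{g>t\}$ with $1/2<t<1$ has perimeter at most
$2\int|Dg|$. Hence the measure
$\mu=\rho^{-\kappa}1_E\,dx+\rho^{1-\kappa}|D1_E|$ has mass at most $C$. Let
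$x\in Z$. If $E$ fills at least half of $B_\rho(x)$, then
$\mu(B_\rho(x))\ge c\rho^{d-\kappa}$. Otherwise, $E$ fills exactly half of some
$B_r(x)$ with $r<\rho$, and the relative isoperimetric inequality gives
$\mu(B_r(x))\ge c\rho^{1-\kappa}r^{d-1}\ge cr^{d-\kappa}$. Vitali's covering lemma
yields $\Ha^{d-\kappa}_{10\rho}(Z)\le C$.
\end{proof}

Finally, we need a form of Savin's theorem \cite{Sa}, for which we give a short
proof. We write $U\in\mathcal S(\eta)$ if $U\in C(\overline B_1)$, $|U|\le1$, and
the following holds: whenever a smooth function $\phi$ touches $U$ locally from
above or below at $y\in B_1$ and $|D\phi(y)|\le1/\eta$, the function $U$ is $C^2$
near $y$ and
\begin{equation}\label{cordes}
|\Delta U(y)|\le\eta\big(|D^2U(y)|+1\big).
\end{equation}

\begin{lemma}\label{lem:flat}
There are $\eta_0,\vartheta,C>0$, depending only on $d$, such that
$\|U\|_{C^{1,\vartheta}(B_{1/2})}\le C$ for all $U\in\mathcal S(\eta_0)$.
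\end{lemma}
\begin{proof}
Let $U_n\in\mathcal S(\eta_n)$ with $\eta_n\to0$. We first show that a subsequence
converges locally uniformly to a harmonic function. We may assume that the graphs of
$U_n$ converge in the Hausdorff distance to a compact set. Let $U^*(y)$ and $U_*(y)$
be the largest and smallest elements of its fiber over $y$. A one-sided bound on
$D^2U_n$ at a contact point, together with \eqref{cordes}, bounds $|D^2U_n|$ and
gives $\Delta U_n=o(1)$ there. Thus $U^*$ is subharmonic and $U_*$ is superharmonic
in the viscosity sense, hence in the usual sense.

Fix $s<1$ and $K$ with $s+2/\sqrt K<1$. Let $T_n^\pm\subset B_1$ be the set of
maximum points of $\pm U_n(y)-\frac K2|y-z|^2$ as $z$ ranges over $\overline B_s$.
The map $y\mapsto y\mp DU_n(y)/K$ sends $T_n^\pm$ onto $\overline B_s$. On
$T_n^\pm$, its differential is nonnegative, with determinant at most
$(1\mp\Delta U_n/(dK))^d=1+o(1)$. Hence $|T_n^\pm|\ge|B_s|-o(1)$, and the points
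belonging to $T_n^+\cap T_n^-$ for infinitely many $n$ form a set of measure at
least $2|B_s|-|B_1|$. At such a point $y$, we have $|U_n(y')-U_n(y)|\le C_K|y'-y|$
for all $y'$ along a subsequence, so $U^*(y)=U_*(y)$. Letting $s\to1$, we get
$U^*=U_*$ a.e. Each of these functions is the pointwise limit of its ball averages,
so they coincide everywhere. This proves the convergence.

It follows that there are $r\in(0,1/4)$ and $C_d$ such that, for small $\eta$, each
$U\in\mathcal S(\eta)$ satisfies $|U-\ell|\le r/2$ in $\overline B_r$ for an affine
function $\ell$ with $|D\ell|\le C_d$. If $C_d\le1/(2\eta)$, then
$2r^{-1}(U-\ell)(r\,\cdot)\in\mathcal S(\eta)$. Iteration gives a
$C^{1,\vartheta}$ expansion at the origin, with $r^\vartheta=1/2$. For
$\eta_0=\eta/2$, this applies to $U(y_0+\cdot/2)$ for every $y_0\in B_{1/2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s:main}

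We solve \eqref{mfgd} for $\delta>0$, prove that the densities are equicontinuous as
$\delta\to0$, and then estimate the vacuum of the limit.

\begin{proposition}[Regularized solutions]\label{prop:reg}
Under the assumptions of Theorem~\ref{thm:main}, for $0<\delta\le1$, system
\eqref{mfgd} has a smooth solution $(m,u)=(m^\delta,u^\delta)$ with $m>0$. With $C$
independent of $\delta$,
\begin{gather}
|u|+|Du|+m\le C,\qquad|\sigma|\le Cm^{1/2},\label{lip}\\
\int\big(|H_m||Dm|^2+m^{1-\tau}|D^2u|^2\big)\le C.\label{sob}
\end{gather}
\end{proposition}
\begin{proof}
\textbf{Step 1:} Pointwise bounds. We test the transport equation with $u$ and use
convexity and Assumption~\ref{a:growth}(b):
\[
\int u=\int m(\xi\cdot Du-H^\delta)\ge-\int mH^\delta(x,0,m)\ge c\int m^{\beta+1}-C.
\]
By Assumption~\ref{a:growth}(a), $u+c|Du|^\alpha\le C(m^\beta+1)$. Together, these
inequalities give $|\int u|+\int|Du|^\alpha\le C$.

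Let $N=1+\|Du\|_\infty$, so that $|u|\le CN$, and let $K=C_1N^{1/\alpha}$ with $C_1$
large. On $\{|Du|\ge K\}$, conditions (a) and (b) give $m\ge1$ and
$m^\beta\approx|Du|^\alpha$. By (c) and \eqref{ell}, on this set,
\[
Aq\cdot q\ge c|Du|^{\gamma-2}|q|^2,\qquad|A|\le C|Du|^{\gamma-2},\qquad
|f^k|+m\le C|Du|^{\gamma-1}.
\]
Let $w=\max\{|Du|,K\}$ and $s\ge1$. We test \eqref{lin} with $u_k(w^s-K^s)$, sum
over $k$, and use Young's inequality to obtain
\[
\int w^{s+\gamma-2}|Dw|^2\le C\int w^{s+\gamma},
\]
with $C$ independent of $s$. Moser's iteration gives
$\|w\|_\infty\le C\|w\|_{\gamma+1}$, and interpolation gives
$\|w\|_\infty\le C\|w\|_1$. Hence $N\le C(1+N^{1/\alpha})$, so $N\le C$. Then (b)
bounds $m$ from above, and (a) gives $m\ge e^{-C/\delta}$. So far, only
Assumptions~\ref{a:mono} and \ref{a:growth} have been used. Since
$H=-u+\delta\log m\le C$, Assumption~\ref{a:vac} applies along the solution and
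gives the bound on $\sigma$.

\textbf{Step 2:} Existence. The Hamiltonians
$tH+(1-t)\big((1+|p|^2)^{\alpha/2}-m^\beta\big)$, $0\le t\le1$, satisfy
Assumptions~\ref{a:mono} and \ref{a:growth} uniformly in $t$. For each of them,
$m\mapsto H^\delta$ is a decreasing diffeomorphism of $\R^+$ onto $\R$. Thus
\eqref{mfgd} is a quasilinear elliptic equation for $u\in C^{2,1/2}(\T)$, whose
solutions are smooth. For $t=0$, it is solved by $(m,u)=(1,0)$. The set of $t$ for
which it is solvable is closed by Step~1 and Lemma~\ref{lem:smooth}.

The linearized operator is Fredholm of index zero. If $v$ is in its kernel and $\mu$
is the corresponding variation of $m$, then
\[
v+\xi\cdot Dv+H_m^\delta\mu=0,\qquad
\mu=\div\big(\mu(\xi+mH_{pm})+mH_{pp}Dv\big).
\]
Testing the second equation with $v$ gives $\int Q^\delta[\mu,Dv]=0$. Hence $\mu=0$,
$Dv=0$, and $v=0$. The set of admissible $t$ is therefore also open, and contains
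$t=1$.

\textbf{Step 3:} Proof of \eqref{sob}. We have
$\int\sigma_k\cdot Du_k=-\int m_ku_k$. Expanding $\sigma_k$ and using \eqref{dHJ},
we find
\begin{align*}
\int Q^\delta[m_k,Du_k]&=\int\big(m_kH_{x_k}-mH_{px_k}\cdot Du_k\big)\\
&=-\int m\big(H_{x_kx_k}+2H_{px_k}\cdot Du_k+H_{x_km}m_k\big).
\end{align*}
By Assumption~\ref{a:vac}, the last integrand is bounded in absolute value by
\begin{equation}\label{G}
G:=C\big(1+m^{(1-\tau)/2}|D^2u|+|H_m|^{1/2}|Dm|\big).
\end{equation}
Summing over $k$ and using Assumption~\ref{a:mono}, we get \eqref{sob}.
\end{proof}

\begin{proposition}[Dichotomy]\label{prop:dich}
For every $\eps>0$ there are $r,\delta_0>0$ such that, if $\delta<\delta_0$ and
$x_0\in\T$, then either $m^\delta\ge\eps$ in $B_r(x_0)$ or $m^\delta\le3\eps$ in
$B_r(x_0)$.
\end{proposition}
\begin{proof}
We drop the superscript $\delta$ from $(m,u)$ and center all balls at $x_0$.
Constants may depend on $\eps$, but not on $\delta$ or $x_0$. Let $N$ bound $|Du|$,
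and set $F(p)=u(x_0)+H(x_0,p,2\eps)$. Since $H_m<0$, there are
$\kappa,r_0,\delta_0>0$ such that, in $B_{r_0}$ and for $\delta<\delta_0$,
\begin{equation}\label{Fm}
F(Du)\ge-\kappa\ \Longrightarrow\ m\ge\eps,\qquad
F(Du)\le\kappa\ \Longrightarrow\ m\le3\eps.
\end{equation}
For $|q|\le N$, let $w_q=F(q)+DF(q)\cdot(Du-q)$. By convexity,
$F(Du)=\max_qw_q$. It therefore suffices to find $r\le r_0$, independent of $q$,
such that each $w=w_q$ satisfies
\begin{equation}\label{alt}
w\ge-\kappa\text{ in }B_r\qquad\text{or}\qquad w\le\kappa\text{ in }B_r.
\end{equation}

Let $e=DF(q)$ and $f=\sum_k(e\cdot e_k)f^k$. By \eqref{lin},
\begin{equation}\label{weq}
\div(\partial_e\sigma-me)=0,\qquad\partial_e\sigma=ADw+f.
\end{equation}
On $\{w\ge-\kappa\}$ we have $m\ge\eps$, so $A$ is uniformly elliptic and $A,f$ are
bounded there. In particular, $w_+$ satisfies \eqref{cacc}.

We claim that there is $\nu>0$ such that, for $\rho\le r_0$,
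\begin{equation}\label{low}
|\{w<0\}\cap B_\rho|\le\nu|B_\rho|\quad\Longrightarrow\quad
w\ge-\kappa\text{ in }B_{\rho/2}.
\end{equation}
Set $k_j=-\kappa(1-2^{-j})$, $\rho_j=(1+2^{-j})\rho/2$,
$E_j=\{w<k_j\}\cap B_{\rho_j}$, and $\varphi=\min\{(k_j-w)_+,k_j-k_{j+1}\}$. Let
$\zeta$ be a standard cutoff between $B_{\rho_{j+1}}$ and $B_{\rho_j}$. We test
\eqref{weq} with $\varphi\zeta^2$ and integrate by parts once more in the term
containing $D\zeta$:
\[
\int_{\{k_{j+1}<w<k_j\}}(ADw+f-me)\cdot Dw\,\zeta^2
=-\int\sigma\cdot\partial_e\big(\varphi D(\zeta^2)\big)
-\int\varphi\,me\cdot D(\zeta^2).
\]
As $\sigma$ and $m$ are bounded everywhere, this gives
$\int|D\varphi|^2\zeta^2\le C4^j\rho^{-2}|E_j|$. The function $\varphi\zeta^2$
vanishes outside $E_j$ and equals $\kappa2^{-j-1}$ on $E_{j+1}$. By the Sobolev and
Cauchy--Schwarz inequalities,
\[
\kappa2^{-j-1}|E_{j+1}|\le C|E_j|^{1/d}\int|D(\varphi\zeta^2)|
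\le C2^j\rho^{-1}|E_j|^{1+1/d}.
\]
Thus $|E_j|\to0$ if $\nu$ is small, which proves \eqref{low}.

Now consider the radii $\rho=4^{-i}r_0/2$. At each of them, either
$w\ge-\kappa$ in $B_{\rho/2}$ by \eqref{low}, or Lemma~\ref{lem:DG} gives
$\sup_{B_{\rho/2}}w_+\le(1-\eta)\sup_{B_{2\rho}}w_++C\rho$. Since $w\le C$, we
reach \eqref{alt} after a bounded number of steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1:} The limit. By Proposition~\ref{prop:dich} and
Lemma~\ref{lem:smooth}, for every $\eps>0$ there is a radius such that, for all
small $\delta$, the oscillation of $m^\delta$ on each ball of that radius is at most
$3\eps$. Along a sequence $\delta\to0$, the pairs $(m^\delta,u^\delta)$ therefore
converge uniformly to $(m,u)$, with $m$ continuous and $u$ Lipschitz. By
Lemma~\ref{lem:smooth}, they converge in $C^\infty_{\rm loc}(\Omega)$, where
$\Omega=\{m>0\}$. Thus \eqref{mfg} holds classically in $\Omega$, and \eqref{sob}
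holds with the integral taken over $\Omega$. By \eqref{lip}, the fluxes converge
uniformly to $\sigma$, extended by zero to $\Sigma$. Hence $\sigma$ is continuous and
\begin{equation}\label{tr}
\int_{\T}(1-m)g=\int_{\T}\sigma\cdot Dg\qquad\text{for all Lipschitz }g.
\end{equation}

\textbf{Step 2:} The vacuum is null. Since $Q\ge0$, we have
$m|H_{pm}|\le Cm^{(1-\tau)/2}|H_m|^{1/2}$. Therefore, in $\Omega$,
\begin{equation}\label{xi}
\xi\cdot Dm=m-1-m\div\xi,\qquad|m\div\xi|\le m^{(1-\tau)/2}G,
\end{equation}
where $G\in L^2(\Omega)$ is as in \eqref{G}. Let $K$ be piecewise smooth, Lipschitz,
and constant near $0$. Taking $g=K(m)$ in \eqref{tr} and using \eqref{xi}, we obtain
\begin{equation}\label{key}
\int_{\T}(1-m)\big(K(m)+mK'(m)\big)=-\int_\Omega mK'(m)\,m\div\xi .
\end{equation}
For $K(m)=\psi(m/\eps)$, the function $mK'(m)$ is uniformly bounded and tends to zero
pointwise as $\eps\to0$. The left-hand side tends to $|\Sigma|$ and the right-hand
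side to zero. Thus $|\Sigma|=0$, and $(m,u)$ is a strong solution.

\textbf{Step 3:} Proof of \eqref{dim}. We may assume $\tau<1$. Let $0<s<1-\tau$ and
$K(m)=\max\{m,\eps\}^{-s}$. Then $(1-s)K\le K+mK'\le K$, $|mK'|\le K$, and
$m^{1-\tau}K\le C$. Hence \eqref{key} gives
\[
(1-s)\int K(m)\le C+C\Big(\int K(m)\Big)^{1/2}.
\]
Therefore $\int m^{-s}<\infty$ and $|\{m\le2\eps\}|\le C\eps^s$. For
$g=\psi(m/\eps)$, this bound and $\int_\Omega m^{\theta-1}|Dm|^2<\infty$ yield
\begin{equation}\label{gbounds}
\int g\le C\eps^s,\qquad\int|Dg|\le C\eps^{(s-1-\theta)/2}.
\end{equation}
Lemma~\ref{lem:cover} applies with $\rho=\eps^{(s+1+\theta)/2}$ and
$\kappa=2s/(s+1+\theta)$. Letting $s\to1-\tau$, we obtain \eqref{dim}.

\textbf{Step 4:} Uniqueness. Let $(\tilde m,\tilde u)$ be a strong solution in the
stated class, with flux $\tilde\sigma$. Set
\[
E=\big(H(x,Du,m)-H(x,D\tilde u,\tilde m)\big)(\tilde m-m)
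+(\tilde\sigma-\sigma)\cdot(D\tilde u-Du).
\]
Where $m,\tilde m>0$, this is the integral of $Q[\tilde m-m,D\tilde u-Du]$ along the
segment joining $(Du,m)$ to $(D\tilde u,\tilde m)$. Where $m>0=\tilde m$, it is at
least that integral, by Fatou's lemma. The Hamilton--Jacobi relations give
\[
E\le(\tilde u-u)(\tilde m-m)+(\tilde\sigma-\sigma)\cdot(D\tilde u-Du).
\]
Since $\gamma'<\beta+1$, both transport equations may be tested with $\tilde u-u$,
so the right-hand side has integral zero. As $m>0$ a.e.\ and $Q$ is positive
definite, $\tilde m=m$ and $D\tilde u=Du$ a.e. The Hamilton--Jacobi equation then
gives $\tilde u=u$.

\textbf{Step 5:} The flow. Let $X_t(x)$, $0\le t<T(x)$, be the maximal flow of $-\xi$
in $\Omega$, and let $J_t$ be its Jacobian. Then
$\frac{d}{dt}(m(X_t)J_t)=(1-m(X_t))J_t$, so $m(x)\le e^tm(X_t)J_t$. Changing
variables,
\[
\int_{\{T>t\}}m(x)\Big|\frac d{dt}\log m(X_t(x))\Big|\,dx
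\le e^t\int_\Omega|\xi\cdot Dm|,
\]
which is finite by \eqref{xi}. Hence, for a.e.\ $x$, the function $\log m(X_t(x))$ is
bounded on bounded subsets of $[0,T(x))$. Such a trajectory stays in a compact subset
of $\Omega$ for bounded times, so $T(x)=\infty$.
\end{proof}

In the remaining sections, $(m,u)$ is this solution, and we use
\eqref{dHJ}--\eqref{ell} in $\Omega$ with $\delta=0$. We also use the following
identity, obtained by two integrations by parts (compare \cite{Ev,GMT}):
\begin{equation}\label{null}
\int\tr(D\sigma\,DY)=\int m\div Y\qquad\text{for all }Y\in C_c^\infty(\Omega;\R^d).
\end{equation}

\section{Proof of Theorem~\ref{thm:cong}}\label{s:cong}

With singular congestion, the eigenvalues of $A$ are comparable to one another. This
allows us to work with the level sets of $|\sigma|$ instead of those of $m$.

\begin{proof}[Proof of Theorem~\ref{thm:cong}]
\textbf{Step 1:} Reduction. In $\Omega$, we have
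$a|Du|^2m^{-\tau}-bm^\beta=V-u$. Thus $|Du|\le Cm^{\tau/2}$, and so $u\in C^1(\T)$
with $Du=0$ on $\Sigma$. Set
\[
\Pi=m|H_m|=\tau a|Du|^2m^{-\tau}+\beta bm^\beta
\ge c\max\{|V-u|,|\sigma|^{2\beta}\}.
\]
Since $mH_{pm}=-\tau\xi$ and $|H_x+DV|\le C\Pi$, formula \eqref{Af} gives
\begin{equation}\label{Acong}
\begin{gathered}
A=2am^{1-\tau}I+(1-\tau)\frac m\Pi\,\xi\otimes\xi\approx m^{1-\tau}I,\\
|f^k|\le C\Big(m+|\sigma|+\frac{|\sigma||DV|}\Pi\Big).
\end{gathered}
\end{equation}

At a point of $\Sigma$ where $u=V$ and $DV\neq0$, the $C^1$ function $V-u$ has a
nondegenerate zero. At a point where $DV$ vanishes to finite order, some derivative of
$V$ has a nondegenerate zero. These points lie in countably many $C^1$ hypersurfaces.
It remains to prove $\dim_{\Ha}Z\le d-1$ for a nonempty compact set $Z\subset\Sigma$
on which either $u\ne V$ everywhere, or $DV$ vanishes to infinite order everywhere.

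Fix $0<\iota<s<1$. For $\rho=2^{-j}$, let $\zeta$ be a cutoff equal to $1$ near $Z$,
supported in $\{\dist(\cdot,Z)<\rho^\iota\}$, with $|D\zeta|\le C\rho^{-\iota}$. Let
$W=\supp\zeta\cap\{|\sigma|\ge\rho^2\}$. In the first case, $\Pi\ge c$ on $W$ for
large $j$. In the second, $\Pi\ge c\rho^{4\beta}$ and $|DV|\le C_n\rho^{n\iota}$ on
$W$ for every $n$. In both cases, $m+|f^k|=o(1)$ uniformly on $W$ as $j\to\infty$.
Since $\div\sigma=m-1$, it follows that, for large $j$,
\begin{equation}\label{pert}
|D\sigma|\ge c\quad\text{and}\quad|D\sigma-AD^2u|\le o(1)|D\sigma|\quad\text{on }W.
\end{equation}
In particular, $\int_W|D\sigma|^2\le C$ by \eqref{sob}.

\textbf{Step 2:} A weighted estimate. For $t\ge\rho^2$, define
\[
I(t)=\int_{\{|\sigma|>t\}}\zeta|\sigma|^{-s}|D\sigma|^2,\qquad
\Phi(z)=\big(1-\psi(|z|/t)\big)|z|^{-s}z.
\]
The matrix $D\Phi(z)$ is symmetric, nonnegative, and bounded by $C|z|^{-s}$. It
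vanishes for $|z|\le t$, and its eigenvalues are at least $(1-s)|z|^{-s}$ for
$|z|\ge2t$. Both $A$ and $D\Phi(\sigma)$ are linear combinations of the identity and
$\sigma\otimes\sigma$. In a common orthonormal eigenbasis, with eigenvalues $A_i$ and
$\phi_l$,
\[
\tr\big(AD^2u\,D\Phi(\sigma)\,AD^2u\big)=\sum_{i,l}A_iA_l\phi_l\,u_{il}^2
\ge c|\sigma|^{-s}|AD^2u|^2\,1_{\{|\sigma|>2t\}},
\]
by \eqref{Acong}. Now take $Y=\zeta\Phi(\sigma)$ in \eqref{null}. The terms containing
$D\zeta$ are at most $C\rho^{-\iota}$. By \eqref{pert}, replacing $D\sigma$ with
$AD^2u$ on the left costs $o(1)I(t)$. The remaining term on the right is also
$o(1)I(t)$, since $m=o(1)$ and $|D\sigma|\le C|D\sigma|^2$. Thus, for large $j$,
\[
I(2t)\le\tfrac14I(t)+C\rho^{-\iota}\qquad\text{for all }t\ge\rho^2.
\]
We have $I(\rho^2)\le C\rho^{-2}$. Iterating $j$ times gives
$I(\rho)\le C\rho^{-\iota}$.

\textbf{Step 3:} Conclusion. The function $g=\zeta\psi(|\sigma|/\rho)$ is smooth and
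equals $1$ near $Z$. Using $|D\sigma|\le C|D\sigma|^2$ again,
\[
\int|Dg|\le C\rho^{-\iota}+C\rho^{s-1}I(\rho)\le C\rho^{s-\iota-1}.
\]
On $\supp g$ we have $m\le1/2$ and $|\sigma|\le2\rho$, so \eqref{tr} gives
$\int g\le4\rho\int|Dg|\le C\rho^{s-\iota}$. By Lemma~\ref{lem:cover},
$\dim_{\Ha}Z\le d-s+\iota$. We conclude by letting $s\to1$ and $\iota\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:reg}}\label{s:reg}

Throughout this section, Assumption~\ref{a:reg} holds and $P=m^\theta$.

\begin{proof}[Proof of Theorem~\ref{thm:reg}(i)]
By \eqref{sob}, the functions $|DP||Dm|$ and $m(|D^2u|^2+|DP|^2)$ are integrable over
$\Omega$. Hence
\begin{equation}\label{comp}
\int_\Omega m\big|D\big(b(x,Du,P)\big)\big|^2<\infty\qquad\text{for every smooth }b.
\end{equation}
This applies to $\xi=h_p(x,Du,P)$. By \eqref{dHJ},
$D^2u\,\xi=-h_sDP-Du-h_x$. Therefore
\[
(D\xi)\xi=b+O(|DP|),\qquad b:=h_{px}\xi-h_{pp}(Du+h_x),
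\]
and \eqref{comp} applies to $b$ as well. Let $\varphi(m)=1-\psi(m/\eps)$. Taking
$Y=\varphi(m)\xi$ in \eqref{null} gives
\[
\int\varphi'(\xi\cdot Dm)^2=-\int\Big(m\varphi\tr(D\xi\,D\xi)
+(\varphi+m\varphi')(D\xi)\xi\cdot Dm+\varphi\,\xi\cdot Dm\Big).
\]
The first term on the right and the contribution of $O(|DP|)$ are bounded uniformly
in $\eps$. After an integration by parts, the other terms equal
\[
\int\Big(m\varphi\div b+\Big(\int_0^m\varphi\Big)\div\xi\Big),
\]
which is bounded by \eqref{comp}. Thus $\int\varphi'(\xi\cdot Dm)^2\le C$. For
$\eps\le1/4$, identity \eqref{tr} with $g=\psi(m/\eps)$ now yields
\[
\tfrac12|\{m\le\eps\}|\le\int m\varphi'|\xi\cdot Dm|
\le C\Big(\int m^2\varphi'\Big)^{1/2}\le C\big(\eps|\{m\le2\eps\}|\big)^{1/2}.
\]
So $y(\eps)=|\{m\le\eps\}|/\eps$ satisfies $y(\eps)\le Cy(2\eps)^{1/2}$ for
$\eps\le1/4$, while $y\le4$ for $\eps\ge1/4$. Hence $y$ is bounded. Then
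\eqref{gbounds} holds with $s=1$, and Lemma~\ref{lem:cover} applies with
$\kappa=2/(2+\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}(ii)]
The Hamiltonian $h(x,p,P(x))$ is continuous, and convex in $p$. Since $u$ is Lipschitz
and solves the equation a.e., it is a viscosity subsolution.

Suppose that $u-\phi$ has a strict local minimum at $x_0$, with $\phi$ smooth, and that
$u+h(x_0,D\phi,P)<0$ there. Let $x_\delta\to x_0$ be local minimum points of
$u^\delta-\phi$. By \eqref{mfgd}, $\delta\log m^\delta(x_\delta)$ has a negative
limit. Hence $1/|H_m^\delta|\le m^\delta/\delta\to0$ at $x_\delta$, and the
coefficients $A,f^k$ of the regularized system tend to zero there. By \eqref{lin} and
\eqref{ell}, at $x_\delta$,
\[
m^\delta-1=\tr(AD^2u^\delta)+\sum_kf^k\cdot e_k
\ge\tr(AD^2\phi)+\sum_kf^k\cdot e_k\longrightarrow0.
\]
This is impossible, because the left-hand side tends to $-1$.
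\end{proof}

For part (iii), we need a quantitative form of Proposition~\ref{prop:dich}. We take
an arbitrary point of $\T$ as the origin; constants will not depend on it. Let
$F(p)=u(0)+h(0,p,0)$ and $N=\|Du\|_\infty$. Since $h_s<0$,
\begin{equation}\label{FP}
cP-C|x|\le F(Du)\le CP+C|x|\qquad\text{in }\Omega.
\end{equation}
If a smooth function $\phi$ touches $u$ from either side at $x$, then $D\phi(x)$ is a
convex combination of limits of $Du$ along $\Omega$, because $|\Sigma|=0$
\cite[Theorem~2.5.1]{Cl}. By the convexity of $F$,
\begin{equation}\label{touch}
F(D\phi(x))\le CP(x)+C|x|.
\end{equation}
For $M>0$ and $|q|\le N$, set
\[
\xi_q=DF(q),\qquad w_q=F(q)+\xi_q\cdot(Du-q),\qquad
S_q=(MI+\xi_q\otimes\xi_q)^{1/2}.
\]
We say that $\mathcal P(M,r)$ holds if, for every $|q|\le N$, we have $w_q\le M$ in
$\Omega\cap rS_qB_1$. Each of these ellipsoids contains $B_{r\sqrt M}$.

\begin{lemma}[Intrinsic alternative]\label{lem:int}
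Let $L=2+1/\theta$. There are $M_0,\kappa_0,c_0\in(0,1)$ such that, if $M\le M_0$,
$r\le M^L$, and $\mathcal P(M,r)$ holds, then either
$\mathcal P((1-\kappa_0)M,c_0r)$ holds or
\begin{equation}\label{second}
|P(x)-P(0)|\le C\Big(\frac{|x|}{r\sqrt M}\Big)^{\vartheta}\qquad\text{for all }x.
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1:} Localization of the gradient. If $|q'-q|\le\sqrt M$, then
$|S_qz|\le C|S_{q'}z|$ for all $z$. Hence $\rho S_qB_1\subset rS_{q'}B_1$ for
$\rho=cr$. Let $x\in\Omega\cap\rho S_qB_1$ and $p=Du(x)$. Choose $q'=q+t(p-q)$, with
$0\le t\le1$, so that $|q'-q|=\min\{|p-q|,\sqrt M\}$. Then, at $x$,
\[
M-w_q\ge w_{q'}-w_q=\int_0^t(1-s)D^2F(q+s(p-q))(p-q)\cdot(p-q)\,ds\ge ct|p-q|^2.
\]
Thus $Z:=1-w_q/M$ is nonnegative and
\begin{equation}\label{loc}
|Du-q|\le C\sqrt M\,(Z+\sqrt Z)\qquad\text{in }\Omega\cap\rho S_qB_1.
\end{equation}

\textbf{Step 2:} Rescaling. Write $S=S_q$ and $x=\rho Sy$ with $y\in B_1$, so that
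$|x|\le CM^2$. Where $Z\le3/4$, \eqref{loc} and \eqref{FP} give $P\approx M$ and
$|\xi-\xi_q|\le C\sqrt M$, if $M_0$ is small. There, the matrix
\begin{equation}\label{Ahat}
\hat A:=M^{1-1/\theta}S^{-1}AS^{-1}
=\Big(\frac PM\Big)^{1/\theta-1}S^{-1}\Big(Ph_{pp}
+\frac{(\xi+\theta Ph_{ps})\otimes\xi}{\theta|h_s|}\Big)S^{-1}
\end{equation}
is bounded and uniformly elliptic, because $|S^{-1}|\le M^{-1/2}$,
$|S^{-1}\xi_q|\le1$, and $M|z|^2+(\xi\cdot z)^2\approx|Sz|^2$. Also
$|f^k|+m\le CM^{1/\theta-1}$ there. By \eqref{lin},
\[
\div_y(\hat AD_yZ+\hat f)=0,\qquad|\hat f|\le C\rho M^{-3/2}\le C\sqrt M
\quad\text{where }Z\le3/4.
\]
The function $v=(3/4-Z)_+$ vanishes where $P<cM$. Extended by zero to $\Sigma$, it is
locally Lipschitz in $B_1$ and satisfies \eqref{cacc} with $\Theta=C\sqrt M$.

Let $\eps>0$ be a small constant, fixed in Step~4. Suppose that
$|\{Z\ge\eps\}\cap B_{1/2}|\ge\eps$ for every $q$. Lemma~\ref{lem:DG} with
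$k_0=3/4-\eps$ then gives $Z\ge\eta\eps-C_\eps\sqrt M\ge\eta\eps/2=:\kappa_0$ in
$B_{1/4}$, if $M_0$ is small. This is the first alternative. From now on, we assume
that $|\{Z\ge\eps\}\cap B_{1/2}|<\eps$ for some $q$.

\textbf{Step 3:} Flatness. Choose $\bar y\in B_{1/2}$ with $Z(\bar y)<\eps$, and let
$\bar q$ be the value of $Du$ at the corresponding point. Define
\[
U(y)=\frac{u(x)-\bar q\cdot x}{\rho M}+\text{const},
\]
normalized to have median zero in $B_{1/2}$. Then $DU=S(Du-\bar q)/M$. With
$\omega=S^{-1}\xi_q$, we obtain from \eqref{loc} that
\begin{equation}\label{DU}
\omega\cdot DU=Z(\bar y)-Z,\qquad|DU|\le C(Z+\sqrt Z+\sqrt\eps)
\qquad\text{a.e.\ in }B_1.
\end{equation}
We claim that $\sup_{B_{1/4}}|U|\to0$ as $\eps\to0$, uniformly in the other
parameters.

Let $\chi=\min\{4v,1\}$, which equals $1$ in $B_{1/2}$ outside a set of measure less
than $\eps$. By \eqref{cacc}, $\int_{B_{1/2}}|D\chi|\le C\sqrt\eps$. By \eqref{DU},
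$\int_{B_{1/2}}\chi|DU|\le C\sqrt\eps$. Poincar\'e's inequality for $\chi\arctan U$
and the normalization of $U$ give
\begin{equation}\label{meas}
\int_{B_{1/2}}|\arctan U|\le C\sqrt\eps.
\end{equation}
Next, let $\Lambda$ be large and $\eps\le\Lambda^{-2}$. By \eqref{DU} and Young's
inequality, $|DU|+\Lambda\omega\cdot DU\le C/\Lambda$. Hence
$z\cdot DU\le C\Lambda^{-2}$ a.e.\ for every $z$ in the ball
$\frac18(\omega+B_{1/\Lambda})$. For these $z$ and all $y\in B_{1/4}$,
\[
U(y+z)-C\Lambda^{-2}\le U(y)\le U(y-z)+C\Lambda^{-2}.
\]
Together with \eqref{meas}, this gives
$\limsup_{\eps\to0}\sup_{B_{1/4}}|U|\le C\Lambda^{-2}$, and the claim follows.

\textbf{Step 4:} Application of Lemma~\ref{lem:flat}. Let $\iota,\eps\le1/4$. Suppose
that a smooth function with gradient $z$, $|z|\le\iota$, touches $U$ at $y\in B_1$.
The corresponding test function for $u$ has gradient $p=\bar q+MS^{-1}z$, and
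\[
F(p)\ge F(q)+\xi_q\cdot(p-q)=M\big(1-Z(\bar y)+\omega\cdot z\big)\ge M/2.
\]
By \eqref{touch}, the contact point belongs to $\Omega$. Thus $U$ is smooth near $y$,
$DU(y)=z$, and $Z(y)\le1/2$.

We have $|p-\bar q|\le\iota\sqrt M$ and $|F(p)-F(\bar q)|\le C\iota M$. Moreover,
$F(Du)=Pk(x,Du,P)+O(M^2)$ for a smooth positive function $k$. So the values of $P/M$
and of $S^{-1}\xi$ at $y$ and $\bar y$ differ by $O(\iota+\sqrt M)$. By
\eqref{Ahat} and \eqref{lin},
\begin{gather*}
|\hat A(y)-\hat A(\bar y)|\le C(\iota+\sqrt M),\\
\tr(\hat AD^2U)(y)=\rho M^{-1/\theta}\Big(m-1-\sum_kf^k\cdot e_k\Big)=O(M).
\end{gather*}
Let $T$ be the square root of the symmetric part of $\hat A(\bar y)$; both $T$ and
$T^{-1}$ are bounded. For small fixed constants $c_1,c_2$, consider
$\tilde U(y')=U(c_1Ty')/(c_2\eta_0\iota)$. We choose first $\iota$ small, then $\eps$
small by Step~3, and then $M_0$ small. The last two estimates show that
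$\tilde U\in\mathcal S(\eta_0)$. By Lemma~\ref{lem:flat}, $u$ is $C^1$ in
$B_{cr\sqrt M}$, and $|Du(x)-Du(0)|\le C(|x|/(r\sqrt M))^\vartheta$ there. The
equation $u+h(x,Du,P)=0$ holds throughout this ball by continuity, which gives
\eqref{second} in the ball. Outside it, \eqref{second} holds because $P$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}(iii)]
We first show that $|P(x)-P(0)|\le C|x|^\nu$, with $C,\nu>0$ independent of the
origin. Since $P$ is smooth in $\Omega$, we may assume $P(0)\le cM_0$ with $c$ small.
By \eqref{FP} and the uniform continuity of $P$, property $\mathcal P(M_0,r_0)$ then
holds for a fixed $r_0\le M_0^L$. We may also assume $c_0\le(1-\kappa_0)^L$. Set
$M_j=(1-\kappa_0)^jM_0$, $r_j=c_0^jr_0$, and $R_j=r_j\sqrt{M_j}$, so that
$M_j\le CR_j^{\nu'}$ for some $\nu'\in(0,1)$.

Whenever $\mathcal P(M_j,r_j)$ holds, the choice $q=Du(x)$ and \eqref{FP} give
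$P\le CM_j$ in $B_{R_j}$. If the first alternative of Lemma~\ref{lem:int} always
occurs, then $P\le C|x|^{\nu'}$. Otherwise, at the first step $j$ where it fails,
\[
|P(x)-P(0)|\le C\min\big\{\max\{|x|,R_j\}^{\nu'},\,(|x|/R_j)^\vartheta\big\}.
\]
Using the first bound for $|x|\ge R_j^2$ and the second for $|x|<R_j^2$, we obtain the
estimate with $\nu=\min\{\nu',\vartheta\}/2$. Hence $P$ and $m$ are H\"older
continuous.

Let $\mathcal L(x,v)=\sup_p\{-v\cdot p-h(x,p,P(x))\}$. For a continuous, convex,
superlinear Hamiltonian, the viscosity solution of the discounted equation is the value
function, and optimal curves exist and are uniformly Lipschitz
\cite[Appendix]{DFIZ}. By part (ii), therefore,
\[
u(x)=\min_{\mathbf x(0)=x}\int_0^\infty e^{-t}\mathcal L(\mathbf x,\dot{\mathbf x})\,dt.
\]
For bounded $v$, the function $\mathcal L$ is $C^{0,\nu}$ in $x$ and has bounded second
derivatives in $v$. Let $\mathbf x$ be optimal for $x$, and let $0<|z|\le T\le1$. Using
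$\mathbf x(t)\pm(1-t/T)_+z$ as competitors for $x\pm z$, and choosing
$T=|z|^{1-\nu/2}$, we get
\[
u(x+z)+u(x-z)-2u(x)\le C\big(|z|^2/T+T|z|^\nu\big)\le C|z|^{1+\nu/2}.
\]
For a continuous function, this inequality implies semiconcavity with modulus
$Cr^{\nu/2}$ \cite[Section~2.1]{CS}. The non-differentiability set of a semiconcave
function with any modulus is countably $(d-1)$-rectifiable; see \cite{AAC} and
\cite[Section~4.1]{CS}.
\end{proof}

\section{Proof of Proposition~\ref{prop:ex}}\label{s:ex}

\begin{proof}
By uniqueness, $m$ and $u$ are even functions of $x_1$ alone. We regard the flux as
a scalar, $\sigma=2m^{1-\tau}u'$. It is odd and continuous, with $\sigma'=m-1$ and
$\int m=1$. Hence $|\sigma|\le\min\{1,C|x_1|\}$.

We claim that $u(0)<\Lambda$ for large $\Lambda$. Let $w=\Lambda-u$. Where $m\ge1$, we
have $|u'|\le1$. Where $0<m\le1$, we have
$|u'|^2=m^\tau(V-u+m^\beta)\le w_++1$. Thus $|w'|\le1+w_+$ a.e. If $w(0)\le0$, then
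Gr\"onwall's inequality gives $w\le1$ for $|x_1|\le1/2$. Therefore
\[
m^\beta\ge u-V\ge\Lambda\big(1-\cos(2\pi x_1)\big)-1,
\]
which contradicts $\int m=1$ when $\Lambda$ is large. This proves the claim.

If $m(0)>0$, then $u$ is smooth near $0$ and $u'(0)=0$, so
$u(0)=\Lambda+m(0)^\beta$, contrary to the claim. Hence $\{x_1=0\}\subset\Sigma$. Now
let $\tau=0$. If $u$ were differentiable at $0$, Theorem~\ref{thm:reg}(ii) would give
the same contradiction. Finally, $|u'|^2\ge V-u\ge c$ a.e.\ near $0$. So
$m=|\sigma|/(2|u'|)\le C|x_1|$ there, and $|\{m\le\eps\}|\ge c\eps$.
\end{proof}

\end{document}
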